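\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\tz}{\tilde\zeta}
\newcommand{\tp}{\tilde\psi}
\newcommand{\tO}{\tilde\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Inverse problems for Maxwell's equations in birefringent media\\ with partial boundary data at one frequency}
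\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inverse boundary value problem for the time-harmonic Maxwell equations when the permittivity and the permeability are unrelated positive definite matrices. For a residual set of smooth media, tangential data at one frequency on an arbitrarily small open part of the boundary determine both tensors up to a change of variables, among all smooth media with the same Taylor series on that part. The main step is that a nondegenerate real-analytic medium is determined among all media of a fixed finite smoothness. We also show that a smooth nonmagnetic anisotropic dielectric cannot be invisible at any frequency.
\end{abstract}

\section{Introduction}

This work concerns the determination of an anisotropic electromagnetic medium from measurements at a single frequency on a small part of its surface. The model for such questions is Calder\'on's problem \cite{C1980}, solved for smooth isotropic conductivities by Sylvester and Uhlmann \cite{SU1987} by means of complex geometrical optics (CGO) solutions. Its counterpart for Maxwell's equations was posed in \cite{SIC1992} and solved for isotropic media with full data in \cite{OPS1993,OS1996}.

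Partial data results for isotropic media have been obtained by reflection \cite{COS2009}, by Carleman estimates \cite{COST}, and for parameters that are known near the whole boundary \cite{BMR2016}. Pichler \cite{P2018}, whose paper is our starting point, used reflections to treat a slab with data on one face or on opposite faces.

Much less is known when the permittivity $\eps$ and the permeability $\mu$ are matrices. Kurylev, Lassas, and Somersalo \cite{KLS2006} solved the time domain problem when $\eps$ and $\mu$ are proportional. Kenig, Salo, and Uhlmann \cite{KSU2011} proved uniqueness at a fixed frequency when both are multiples of one known tensor that admits a limiting Carleman weight and satisfies a simplicity condition. Proportionality means that the two polarizations travel at the same speed, and it fails for every anisotropic nonmagnetic material. In the remaining, \emph{birefringent}, case there are results on the boundary values of the tensors \cite{HT2023} and on the support of an inhomogeneity \cite{CC2003}. We know of no interior uniqueness theorem at a fixed frequency in which the competing birefringent medium is merely smooth.

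For the anisotropic Calder\'on problem, uniqueness between two analytic metrics is classical \cite{LU2001}. Local rigidity of Euclidean and conformally Euclidean metrics was proved in \cite{L2026,MS2026}, and the recent preprint \cite{OAI2026} treats arbitrary smooth metrics with data on one boundary patch. That proof uses small spheres and spherical harmonics adapted to a single conformal class. A birefringent medium carries two conformal classes, coupled by the equations, and neither need admit a limiting Carleman weight.

We now formulate the problem. Let $\Omega\subset\RR^3$ be a bounded domain with smooth boundary, let $\Gamma\subset\partial\Omega$ be nonempty, open and connected, and let $\omega>0$. A \emph{medium} is a pair $m=(\eps,\mu)$ of real symmetric positive definite matrix functions on $\overline\Omega$. We consider
\begin{equation}\label{eq:ME}
\nabla\wedge E-i\omega\mu H=0,\qquad \nabla\wedge H+i\omega\eps E=0\quad\text{in }\Omega,
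\end{equation}
and the partial Cauchy data set
\[
C_\Gamma(m;\omega)=\big\{(\nu\wedge E|_\Gamma,\nu\wedge H|_\Gamma):\ (E,H)\in H_{\rm curl}(\Omega)^2\text{ solves \eqref{eq:ME}},\ \supp(\nu\wedge E)\subset\Gamma\big\}.
\]
Resonant frequencies are allowed. A diffeomorphism $\Psi$ acts on $E,H$ as on one-forms, and on each tensor by $\Psi^*\eps=(\det D\Psi)(D\Psi)^{-1}(\eps\circ\Psi)(D\Psi)^{-T}$. We call $m_1$ and $m_2$ \emph{equivalent} if $m_1=\Psi^*m_2$ for a diffeomorphism $\Psi$ of $\overline\Omega$ that is the identity on $\Gamma$. Equivalent media have the same data. Our main result is a converse.

\begin{theorem}\label{thm-generic}
There is a residual set $\mathcal R$ in the space of $C^\infty$ media on $\overline\Omega$, independent of $\Gamma$ and $\omega$, with the following property. Let $m_1\in\mathcal R$, and let $m_2$ be any smooth medium that agrees with $m_1$ to infinite order on $\Gamma$. If $C_\Gamma(m_1;\omega)=C_\Gamma(m_2;\omega)$ for one $\omega>0$, then $m_1$ and $m_2$ are equivalent.

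The same holds within the space of nonmagnetic media, $\mu=\mu_oI$ with a fixed constant $\mu_o$, and there the conclusion is $\eps_1=\eps_2$.
\end{theorem}

The medium $m_2$ need not be generic or close to $m_1$. The theorem rests on a result for an explicit dense class. A medium is \emph{biaxial} at $x$ if $\mu^{-1}\eps(x)$ has three distinct eigenvalues. The quadratic forms $\eps^{-1}$ and $\mu^{-1}$ are then proportional on exactly two planes, the \emph{circular planes}. A medium is \emph{nondegenerate} if, outside a closed set $\cU$ of zero two-dimensional Hausdorff measure, it is biaxial and both local fields of circular planes are bracket generating.

\begin{theorem}\label{thm-analytic}
There is an absolute constant $k$ with the following property. Let $m_1$ be nondegenerate and real-analytic on $\overline\Omega$, and let $m_2\in C^k(\overline\Omega)$ agree with $m_1$ up to order $k$ on $\Gamma$. If $C_\Gamma(m_1;\omega)=C_\Gamma(m_2;\omega)$ for one $\omega>0$, then $m_1$ and $m_2$ are equivalent by a $C^k$ diffeomorphism.
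\end{theorem}

The same method shows that there are no invisible nonmagnetic media.

\begin{theorem}\label{thm-vacuum}
Let $m_1=(\eps_oI,\mu_oI)$ be constant, and let $m_2=(\eps,\mu_oI)\in C^k(\overline\Omega)$ agree with $m_1$ up to order $k$ on $\Gamma$. If $C_\Gamma(m_1;\omega)=C_\Gamma(m_2;\omega)$ for one $\omega>0$, then $\eps=\eps_oI$.
\end{theorem}

We do not claim uniqueness for every smooth medium, and we do not treat conducting media. As in \cite{P2018}, agreement of the parameters on the accessible boundary is assumed. This assumption is not needed for measurements in an interior open set; see Remark \ref{rem-interior}.

The proof continues the equality of the media across a hypersurface. The data give an operator $T$ that takes local solutions for $m_1$ to local solutions for $m_2$, and we show that $Tu(x)$ depends on $u$ only in smaller and smaller neighborhoods of $x$. This plan, in which a bound on the difference of the coefficients and a bound on the radius improve each other, is taken from \cite{OAI2026}. So is the outline of the global argument, which goes back to \cite{LU2001,LLS2020}. No theorem of \cite{OAI2026} is used. Playing a quadratic error against a loss of derivatives is also the mechanism of \cite{L2026,MS2026}, and half-space bounds for exponential solutions were used for the linearized local problem in \cite{DKSU2009}.

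The new part is the way the neighborhoods are shrunk in the presence of two characteristic cones. We use complex polydiscs, which the analyticity of $m_1$ makes available, and apply $T$ to holomorphic families of local CGO solutions. A Carleman estimate in the space variables and the parameters together then plays the role of Hartogs' lemma. The intersection points of the two cones force the changes of variables for $\eps$ and $\mu$ to coincide, and this is why one frequency suffices.

The paper is organized as follows. Section \ref{sec:aug} contains the reduction to an elliptic system, the CGO solutions, and the linearized problem. Section \ref{sec:local} proves local uniqueness. Theorems \ref{thm-analytic} and \ref{thm-vacuum} are proved in Section \ref{sec:global}, and Theorem \ref{thm-generic} in Section \ref{sec:generic}. The Carleman estimates are proved in the appendix.

\section{Reduction of Maxwell's equations to an elliptic system}\label{sec:aug}

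Constants $C,c>0$ may depend on the media. We write $n_*$ for absolute constants, independent of the media and of $k$, whose value may increase from line to line. A bound on ``the derivatives'' of a function refers to derivatives up to such an order. We write $x=(x',x_3)$, and $B_d$ is the ball of radius $d$ about $0$. The dot product is bilinear.

After replacing $H$ by $iH$, the system \eqref{eq:ME} reads $Pu=0$, where $u=(E,H)$ and
\[
Pu=(\nabla\wedge H-\omega\eps E,\ \nabla\wedge E-\omega\mu H).
\]
This operator is real and formally symmetric. Up to first order terms,
\[
\eps^{jl}\partial_j\partial_lE_i=\eps^{jl}\partial_j(\partial_lE_i-\partial_iE_l)+\partial_i\nabla\cdot(\eps E),
\]
and $-\omega\nabla\cdot(\eps E)$ is the divergence of the first component of $Pu$. The same holds for $H$. Hence there is a second order operator $\mathcal D$ such that
\begin{equation}\label{eq:elliptic}
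\cP:=\mathcal DP=\mathrm{diag}\big(\eps^{jl}\partial_j\partial_l\,I_3,\ \mu^{jl}\partial_j\partial_l\,I_3\big)+\text{first order terms}.
\end{equation}
Interior estimates, unique continuation and three-ball inequalities therefore hold for $P$; see also \cite{EY2006}.

\subsection{Carleman estimates}

The first lemma follows from the classical Carleman estimate.

\begin{lemma}\label{lem-classical}
Let the medium be $C^k$ in $B_d$. For every $C_1$ there are $C,C_2$ and $d'$ with the following property. Let $\lambda\ge1$, $a>0$, and let $\ell(x')$ be real with derivatives bounded by $C_1\lambda$. Suppose that $w$ vanishes for $x_3<-1/\lambda$ and that in $B_d$
\[
|w|\le a\,e^{\ell+C_1\lambda},\qquad |\nabla^jPw|\le a\,e^{\ell+C_1\lambda x_3}\quad(j\le3).
\]
Then $|w|\le C\lambda^{n_*}a\,e^{\ell+C_2\lambda x_3}$ in $B_{d'}$.
\end{lemma}

The second lemma concerns solutions depending holomorphically on parameters. Let $\cX_0\Subset\cX$ be bounded open sets in $\RR^3$, let $Z\subset(\CC/2\pi i\mathbb Z)\times\CC$ be open, and put $\lambda=|e^{z_1}|$ for $z\in Z$. Let $\Phi(x,z)$ be real, and let $g$ be $\eps$ or $\mu$. For $\sigma\in\RR^3$ and a \emph{multiplier} $\cc(x,z,\sigma)\in\CC^2$, set
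\[
\tz=\nabla_x\Phi+i\sigma,\quad v=e^{-z_1}g\tz,\quad W=\bar v\cdot\partial_x+\cc\cdot\partial_z,\quad D_j=\partial_{\bar z_j}+i(\partial_{\bar z_j}\nabla_x\Phi)\cdot\partial_\sigma,
\]
\begin{equation}\label{eq:levi}
\cL=\Phi''(W,\overline W)+\tfrac12\re\big(e^{-z_1}(Wg)\tz\cdot\tz\big)+\tfrac12\sum_{j,l}D_j\cc_l\,\overline{D_l\cc_j}.
\end{equation}
Here $\Phi''$ is the real Hessian in $(x,z)$, extended bilinearly.

\begin{lemma}\label{lem-carleman}
Let $\tau\ge1$. Assume that $|\nabla_x\Phi|\ge c\lambda$, that the derivatives of $\Phi$ are $O(\lambda)$, and that $\Phi_{z\bar z}$ and its derivatives are $O(\lambda/\tau)$. Let $e(x,z)$ be real and $O(\lambda)$ with its derivatives. For each $g\in\{\eps,\mu\}$ let a multiplier be given that is supported in $|\sigma|\le C\lambda$ and is $O(\tau)$ with its derivatives in $(x,z,\sigma/\lambda)$.

There is $C_0$, depending only on $\cX_0$, $\cX$, these bounds, and bounds for the coefficients and the ellipticity of $\cP$, with the following property. Suppose that $\lambda\ge C_0\tau$ on $Z$ and that for both $g$
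\begin{equation}\label{eq:levicond}
\cL\le-C_0\tau+e\qquad\text{whenever } g\tz\cdot\tz=0 .
\end{equation}
Then every $w\in C_c^2(\cX_0\times Z)$ with $ew=0$ satisfies
\[
\|e^{-\Phi}w\|_{L^2}\le C\|e^{-\Phi}\cP w\|_{L^2}+C\|\lambda e^{-\Phi}\bar\partial_zw\|_{L^2}.
\]
\end{lemma}

Only the values of $\cc$ near the set $g\tz\cdot\tz=0$ enter \eqref{eq:levicond}, so we omit the cutoff in $\sigma/\lambda$ when we specify a multiplier.

\subsection{Construction of CGO solutions}\label{sec:cgo}

For the rest of this section $m$ is analytic near $0$, and we are in one of two cases:
\begin{itemize}
\item[(A)] $m$ is biaxial at $0$;
\item[(B)] $\eps=\mu=I$ and $\omega=1$.
\end{itemize}
Write $u_t=(E_1,E_2,H_1,H_2)$. Given $u_t$ on a plane $x_3=s$, the third components of the curl equations determine $E_3,H_3$ there. The other four equations and the two divergence equations form a first order system in normal form, which propagates these two constraints. So the Cauchy--Kovalevskaya theorem applies. Let $U^s_\eta$ be the $6\times4$ matrix solution with $u_t=e^{\eta\cdot x'}I_4$ on $x_3=s$. It is entire in $\eta\in\CC^2$ and holomorphic in $(x,s)$ in a fixed complex neighborhood of $0$, and
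\begin{equation}\label{eq:CK}
|U^s_\eta(x)|\le C\langle\eta\rangle\,e^{\re(\eta\cdot x')+C|\eta||x_3-s|}.
\end{equation}

For $g\in\{\eps,\mu\}$ let $\cC_g=\{\zeta\in\CC^3\setminus0:g(0)\zeta\cdot\zeta=0\}$. We call $\zeta=(\eta,\zeta_3)\in\cC_g$ \emph{regular} if the following hold: $\eta_1\neq0$; the points of $\cC_\eps\cup\cC_\mu$ above $\eta$ are distinct (four in case (A), two in case (B)); and, in case (A), the vector $g(0)\zeta$ is not null for both $\eps(0)^{-1}$ and $\mu(0)^{-1}$. The remaining points lie on finitely many complex lines. After a rotation in $x'$, all points above $\eta=(1,0)$ are regular. For regular $\zeta\in\cC_g$ let $\varphi(x;s,\zeta)$ be the holomorphic solution of
\[
g\nabla\varphi\cdot\nabla\varphi=0,\qquad \varphi|_{x_3=s}=\eta\cdot x',\qquad\nabla\varphi(0;0,\zeta)=\zeta .
\]
It is homogeneous of degree one in $\zeta$ over $\CC$.

\begin{lemma}\label{lem-cgo}
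For large $\eta$ in a conic neighborhood of a regular direction, and $(x,s)$ in a complex neighborhood of $0$, there are holomorphic solutions $u^s_\zeta=e^{\varphi}b$ of $Pu=0$, smooth in $\eta$, with
\[
b=O(|\eta|),\qquad\bar\partial_\eta u^s_\zeta=O(e^{-c|\eta|}),\qquad U^s_\eta=\sum_{\zeta\text{ above }\eta}u^s_\zeta+O(e^{-c|\eta|}).
\]
On a shell $|\eta|\asymp t$ they can be changed by solutions of size $O(e^{-ct})$ so as to be holomorphic in $\eta$. In case (A), the columns of the leading term of $b$ are multiples of $(\nabla\varphi,0)$ for $\zeta\in\cC_\eps$ and of $(0,\nabla\varphi)$ for $\zeta\in\cC_\mu$, and they do not all vanish on $x_3=s$.
\end{lemma}

\begin{proof}
In case (B) these are plane waves. In case (A) we use the majorant method, as in \cite{W1972}. We solve the Cauchy problem for $\cP$, with the data of $U^s_\eta$, by a formal sum $\sum_\zeta e^{\varphi}\sum_{n\ge0}b_{\zeta,n}$, where $b_{\zeta,n}$ has degree $1-n$ in $\eta$.

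Take $\zeta\in\cC_\eps$; the other cone is symmetric. The $H$-part of $b_n$ is given algebraically by first derivatives of $b_{n-1}$ and second derivatives of $b_{n-2}$. The $E$-part solves a transport equation transversal to $x_3=s$, whose right-hand side contains the $H$-part of $b_n$ and second derivatives of $b_{n-1}$. Its initial value comes from an invertible $2\times2$ system whose right-hand side contains the algebraic parts and first derivatives of the $b_{\zeta,n-1}$. Put $\theta(t)=(\delta-t)^{-1}$. For $\delta$ small, then $L$ large, and then $K$ large, induction gives
\[
b_{\zeta,n}\ll K^{n+1}\theta^{(n)}\big(x_1+x_2+L(x_3-s)\big),\qquad|\eta|=1 .
\]
Thus $|b_{\zeta,n}|\le C^{n+1}n!\,|\eta|^{1-n}$. Truncate at $n\approx c|\eta|$, smoothly in $\eta$, or at a fixed $n\approx ct$ on a shell. By the Cauchy--Kovalevskaya estimates the truncated sum differs from $U^s_\eta$ by $O(e^{-c|\eta|})$ in a smaller neighborhood.

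Now expand $PU^s_\eta=0$ in powers of $1/|\eta|$ at $x_3=s+y/|\eta|$. The coefficients are exponential polynomials in $y$ with four distinct exponents. So each of the four formal series separately solves Maxwell's equations. Each truncated series therefore solves them up to $O(e^{-c|\eta|})$, and the Cauchy--Kovalevskaya theorem removes this error. We shrink the neighborhood so that $|\varphi|\le c|\eta|/2$.

The curl equations give the form of the leading term. Finally, on $x_3=s$ the part of degree one of the electric field of $U^s_\eta$ is normal, and is nonzero for some column. Both roots on $\cC_\eps$ must contribute to it, and similarly for $H$.
\end{proof}

\subsection{The linearized problem}\label{sec:lin}

Consider case (A), and a scalar differential operator $q_E(x,\partial)\cdot E+q_H(x,\partial)\cdot H$ of order $n$, acting on solutions. Its \emph{symbol} is the pair of forms $q_E\cdot\zeta$ on the cone $\eps(x)\zeta\cdot\zeta=0$ and $q_H\cdot\zeta$ on the cone $\mu(x)\zeta\cdot\zeta=0$, formed from the principal parts. If the first form vanishes, then $q_E=a\,\eps\zeta+\zeta\wedge b$ with polynomials $a,b$, and likewise for the second. So an operator with zero symbol reduces to order $n-1$ by the curl and divergence equations. Conversely, an operator that annihilates all solutions at $x$ has zero symbol there, by Lemma \ref{lem-cgo} with base point $x$. Hence the $n$-jets of solutions form a vector bundle near $0$, spanned by finitely many analytic solutions. In case (B) this follows from translation invariance.

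To fix the coordinates in case (A) we use six solutions $u^j=(E^j,H^j)$ and the functions
\begin{equation}\label{eq:gauge}
X^i(u^1,\dots,u^6)=\frac{\det(E^{3+i},E^2,E^3)}{\det(E^1,E^2,E^3)},\qquad i=1,2,3,
\end{equation}
which transform as scalars. By the above, every $1$-jet satisfying the curl and divergence equations belongs to a solution. So we can take real solutions with $E^i(0)=e_i$, $u^{3+i}(0)=0$, and $\nabla E^{3+i}(0)$ symmetric and $\eps$-trace free with first row $e_i$. Then $X=(X^1,X^2,X^3)$ is a coordinate system near $0$. We call any six real solutions for which $X$ is a coordinate system a \emph{gauge}.

Let $Q=\sum_{|\alpha|\le M}Q_\alpha(x)\partial_{x'}^\alpha$, with $6\times4$ coefficients, act on $u_t$. Let $h=-\omega\,\mathrm{diag}(\delta\eps,\delta\mu)$, with $\delta\eps,\delta\mu$ symmetric, and with $\delta\mu=0$ in case (B). Let $\cE$ be the list of the fields $(PQ+h)u$, where $u$ runs over finitely many solutions that span the $(M+1)$-jets. In case (A) we fix a gauge and add to the list the first variation of $X$ under $u^j\mapsto u^j+Qu^j$.

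\begin{lemma}\label{lem-linear}
There is $n(M)$, depending only on $M$, such that if $Y=(h,(Q_\alpha))$ is sufficiently differentiable and vanishes for $x_3<0$, then near $0$
\[
|Y(x)|\le C\sup_{0\le t\le x_3}\ \sum_{j\le n(M)}|\nabla^j\cE(x',t)| .
\]
\end{lemma}

\begin{proof}
Write $f\approx0$ if $f$ and its derivatives satisfy bounds of this form. This property is preserved by differentiation, by linear algebra of constant rank, and by solving linear ordinary differential systems in $x_3$ with zero initial data. Every step below uses a number of derivatives that depends only on $M$. We have $PQ+h\approx0$ as an operator on solutions.

\emph{Case (A).} With $Q=(Q_E,Q_H)$ this says
\begin{gather}
\nabla\wedge Q_H-\omega\eps Q_E\approx\omega\,\delta\eps E,\qquad\nabla\wedge Q_E-\omega\mu Q_H\approx\omega\,\delta\mu H,\label{eq:lincurl}\\
\nabla\cdot(\eps Q_E+\delta\eps E)\approx0,\qquad\nabla\cdot(\mu Q_H+\delta\mu H)\approx0 .\label{eq:lindiv}
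\end{gather}
We use that a vector polynomial $q$ with $\zeta\wedge q=0$ on a nondegenerate quadratic cone is a polynomial multiple of $\zeta$ there; this holds because the cone is normal.

Suppose that $Q$ has order $n\ge1$. By \eqref{eq:lincurl}, the symbols of $Q_E$ and $Q_H$ on both cones are $\approx$ multiples of $\zeta$. By \eqref{eq:lindiv}, the symbol of $Q_E$ on the $\mu$-cone and that of $Q_H$ on the $\eps$-cone are $\approx0$. There remain $a_\eps\zeta$ for $Q_E$ on the $\eps$-cone and $a_\mu\zeta$ for $Q_H$ on the $\mu$-cone, with $a_\eps,a_\mu$ of degree $n$.

If $n\ge2$, apply $\cP Q+\mathcal Dh\approx0$ to a formal CGO solution on the $\eps$-cone with leading amplitude $b_0$. The leading amplitude of $Qu$ is $a_\eps(x,\nabla\varphi)b_0$. It satisfies, up to $\approx0$, the same transport equation as $b_0$, since that equation arises at order $n+1$ and $\mathcal Dh$ has order two. Using finitely many phases we obtain for the Poisson bracket
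\[
\{\eps\zeta\cdot\zeta,\,a_\eps\}\approx0\quad\text{on the }\eps\text{-cone}.
\]
This is the conformal Killing equation, which is of finite type (compare \cite{DS2011}). Indeed, its symbol is multiplication by $\theta\cdot\eps\zeta$, which is injective for every complex $\theta\ne0$. By the Nullstellensatz, all derivatives of $a_\eps$ of some order are expressed through lower ones and derivatives of the equation. Integrating in $x_3$ gives $a_\eps\approx0$, and likewise $a_\mu\approx0$. So the order of $Q$ can be reduced to one.

Now $a_\mu=V_0\cdot\zeta$ for a vector field $V_0$. Subtract from $Q$ the Lie derivative along $V_0$, and change $h$ by the corresponding Lie derivative of the medium. Then \eqref{eq:lincurl} and \eqref{eq:lindiv} still hold, and
\[
Q_E\approx\nabla(V\cdot E)+a_{11}E+a_{12}H,\qquad Q_H\approx a_{21}E+a_{22}H
\]
with a vector field $V$ and matrices $a_{ij}$. The first order symbols in \eqref{eq:lincurl} show that $a_{11},a_{12},a_{22}$ are $\approx$ scalars, and that $\zeta\wedge a_{21}\zeta\approx\omega(V\cdot\zeta)\eps\zeta$ on the $\eps$-cone. Thus $a_{21}\zeta\approx-\omega V\wedge\eps\zeta+a_0\zeta$ with a scalar $a_0$. The second equation in \eqref{eq:lindiv} gives
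\[
\omega\,V\cdot(\eps\zeta\wedge\mu\zeta)\approx a_0\,\mu\zeta\cdot\zeta\quad\text{on the }\eps\text{-cone}.
\]
Since the medium is biaxial, the two cones meet transversally in four lines, which span $\CC^3$. On these lines $\eps\zeta\wedge\mu\zeta$ is a nonzero multiple of $\zeta$. Hence $V\approx0$ and $a_{21}\approx0$. The first equation in \eqref{eq:lindiv}, on the $\mu$-cone, gives $a_{12}\approx0$. The zeroth order terms in \eqref{eq:lincurl} now give $\nabla a_{11}\approx0$ and $\nabla a_{22}\approx0$, so that $a_{11},a_{22}\approx0$.

The original $Q$ is therefore $\approx$ the Lie derivative along $V_0$. The first variation of $X$ is then $\approx V_0\cdot\nabla X$, so $V_0\approx0$. Hence $Q\approx0$, and then $h\approx0$.

\emph{Case (B).} Here $PQ+h=0$ is a system with constant coefficients for $Y$. We show that it has no nonzero solution $e^{\theta\cdot x}Y_0$ with $\theta\in\CC^3\setminus0$. By the Nullstellensatz, some $\partial_3^nY$ is then a differential consequence of the system, which proves the lemma.

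Let $\zeta$ and $\zeta'=\zeta+\theta$ be independent with $\zeta\cdot\zeta=\zeta'\cdot\zeta'=-1$. Pairing plane waves shows that the form $\delta\eps_0$ vanishes on $\zeta^\perp\times\zeta'^\perp$. Hence
\[
\delta\eps_0=a\,\zeta\otimes\zeta+a'\,\zeta'\otimes\zeta'.
\]
If $\theta\cdot\theta\neq0$, two different planes $\mathrm{span}(\zeta,\theta)$ occur. Then $\delta\eps_0$ is a multiple of $\theta\otimes\theta$, and this has the stated form only if it is zero. If $\theta\cdot\theta=0$, we may take $\zeta=\zeta_0+t\theta$ for all $t$. The entries of $\delta\eps_0$ in the basis $(\zeta_0,\theta)$ then satisfy $t(t+1)e_{11}-(2t+1)e_{12}+e_{22}=0$ for all $t$, so they vanish. Thus $h=0$. Since $\zeta+\theta$ is noncharacteristic for generic characteristic $\zeta$, the operator $Q$ annihilates all plane waves, and $Q=0$.
\end{proof}

\section{Local uniqueness across a hypersurface}\label{sec:local}

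Let $m$ be analytic and $m'$ be $C^k$ near $0$, with $m'=m$ for $x_3\le0$. Denote their operators by $P$ and $P'=P+h$. We assume that for every small $d$ there is $d'>0$ such that:
\begin{itemize}
\item[(T1)] There is a linear map $T$, bounded in the supremum norms, from solutions of $Pu=0$ in $B_d$ to solutions of $P'u=0$ in $B_{d'}$, with $Tu=u$ for $x_3<0$.
\item[(T2)] For every $\delta>0$ we have $\sup_{B_{d'}\cap\{x_3\ge0\}}|Tu|\le C_\delta\sup_{B_d\cap\{x_3>-\delta\}}|u|$.
\end{itemize}
By unique continuation, the germ of $Tu$ does not depend on $d$.

\begin{proposition}\label{prop-local}
Assume (T1) and (T2). In case (A), assume that $\{x_3=0\}$ is not a circular plane at $0$, and that $X(Tu^1,\dots,Tu^6)=X(u^1,\dots,u^6)$ for some gauge. In case (B), assume that $\mu'=I$. If $k$ exceeds an absolute constant, then $m'=m$ near $0$.
\end{proposition}

The proof has three steps. We show that $Tu(x)$ depends on $u$ only in a polydisc of radius $Cx_3$, then in one of radius $o(x_3)$, and finally only at $x$. Throughout, $R=T-I$, so that $P'Ru=-hu$. Also $k'=k-n_*$, with $n_*$ large enough for the estimates below.

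\subsection{A first localization}

Define $6\times4$ matrices $R_\alpha$, $\alpha\in\mathbb N^2$, and a family of norms by
\begin{equation}\label{eq:symbol}
e^{-\eta\cdot x'}(RU^s_\eta)(x)\big|_{s=x_3}=\sum_\alpha R_\alpha(x)\eta^\alpha,\qquad\|R(x)\|_r=\sum_\alpha\alpha!\,|R_\alpha(x)|\,r^{-|\alpha|}.
\end{equation}
The $R_\alpha$ are $C^{k'}$ and vanish for $x_3<0$. Let $u$ be a solution that is holomorphic in a complex ball about $0$. Expanding its Cauchy data in a Taylor series, we find for $x$ near $0$ and small $r$
\begin{equation}\label{eq:expand}
Ru(x)=\sum_\alpha R_\alpha(x)\partial_{x'}^\alpha u_t(x),\qquad|Ru(x)|\le\|R(x)\|_r\sup_{y'\in\CC^2,\ |y_j-x_j|\le r}|u(y',x_3)| .
\end{equation}
Conversely, let $0<\vartheta\le1$. Suppose that the series in \eqref{eq:symbol} is bounded by $ae^{\lambda r}$ on the torus $|\eta_1|=\lambda$, $|\eta_2|=\vartheta\lambda$, for every $\lambda\ge1/r$. Cauchy's inequality with $\lambda=(|\alpha|+1)/r$ then gives
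\begin{equation}\label{eq:cauchy}
\|R(x)\|_{6r/\vartheta}\le Ca .
\end{equation}

Apply Lemma \ref{lem-classical} to $RU^s_\eta$, with $\ell=\re\eta\cdot x'$ and $\lambda=\langle\eta\rangle$. By \eqref{eq:CK} and $|\nabla^jh|\le Cx_3^{k-j}$, we may take $a=C\lambda^{n_*-k}e^{C\lambda|s|}$. Then \eqref{eq:cauchy} gives
\begin{equation}\label{eq:wide}
\|R(x)\|_{Cx_3}\le Cx_3^{k'+1},\qquad x_3>0 .
\end{equation}

\subsection{Growth of the transferred CGO solutions}

\begin{proposition}\label{prop-thin}
For every $\kappa>0$ we have $\|R(x)\|_{\kappa x_3}\le C_\kappa x_3^{k'}$ for all $x$ with $x_3>0$ in a neighborhood of $0$ depending on $\kappa$.
\end{proposition}

Fix one cone $\cC=\cC_{g_0}$, $g_0\in\{\eps,\mu\}$, and put $w(x;s,\zeta)=Ru^s_\zeta(x)$. By \eqref{eq:expand} and \eqref{eq:wide},
\begin{equation}\label{eq:apriori}
|\zeta|^{k'}|e^{-\varphi}w|\le C'e^{C|\zeta|x_3}
\end{equation}
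for $(x,s)$ near $0$. The neighborhood and $C'$ are uniform on compact sets of regular directions, and $C$ does not depend on the direction at all. For regular $\zeta^0$ define
\[
f(\zeta^0)=\limsup\ \frac1{tx_3}\log^+\Big(t^{k'}|e^{-\varphi}w|(x;s,t\zeta)\Big),
\]
where $(x,s,\zeta)\to(0,0,\zeta^0)$, $x_3>0$ and $tx_3\to\infty$. Changes of $u^s_\zeta$ of size $e^{-ct}$ do not affect $f$, so we may use the holomorphic version on each shell. Then $f$ is locally a decreasing limit of regularized suprema of plurisubharmonic functions. It is positively homogeneous of degree one, and $0\le f\le C|\zeta|$. Hence it extends across the exceptional lines to a plurisubharmonic function on $\cC$. Until the end of this subsection, tensors are evaluated at $0$.

\begin{lemma}\label{lem-f}
(a) If $\re\zeta=-e_3$, then $f(\zeta)\le1$.

(b) Let a smooth function $f_0$ touch $f$ from above at $\zeta^0\in\cC$, with $df_0(\zeta^0)=\re(y\cdot d\zeta)$, $y\in\CC^3$. Assume that $f(\zeta^0)>0$ and $\tilde\xi:=\re\zeta^0+f(\zeta^0)e_3\ne0$. Then there are $g\in\{\eps,\mu\}$ and $\tz\in\cC_g$ with $\re\tz=\tilde\xi$ such that $v=g\tz$ satisfies $v+v_3y\in\CC\,g_0\zeta^0$.
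\end{lemma}

\begin{proof}
(a) Let $\zeta^0$ be regular with $\re\zeta^0=-e_3$, and put $\ell=\re\varphi(x',0;s,t\zeta)$. In a small half ball $x_3\ge0$ we have $\re\varphi\le\ell$. Given $\delta>0$, the function $\ell$ and its derivatives are at most $\delta t$ in modulus once $(s,\zeta)$ is close to $(0,\zeta^0)$. By (T2), $|w|\le C_\delta e^{C\delta t}$. Lemma \ref{lem-classical} with $\lambda=\delta t$ gives $|w|\le C_\delta t^{-k'}e^{\ell+C\delta tx_3}$, with $C$ independent of $\delta$. Since $\re\varphi=\ell-tx_3(1+o(1))$, we get $f(\zeta^0)\le1$. The curve $\re\zeta=-e_3$ in $\cC$ contains only finitely many exceptional points. The bound holds there too, because a real-analytic curve is not thin in its complexification.

(b) We may assume that $f\le f_0-|\zeta-\zeta^0|^2$ near $\zeta^0$. Suppose first that $\zeta^0$ is regular and that the conclusion fails. Take a sequence $(x^n,s_n,t_n,\zeta^n)$ realizing $f(\zeta^0)$, and put $\lambda_n=t_nx_3^n$. Rescale by $x=(x^{n\prime},0)+x_3^nX$, and divide $w(x;s_n,t_n\zeta)$ and $e^\varphi$ by the value of $e^{\varphi}$ at $X=0$, which is holomorphic in $\zeta$. Introduce $z$ by $\lambda_n\eta=e^{z_1}(1,z_2)$, and use the weight
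\[
\Phi_n=\re\varphi+\lambda_n\big(X_3f_0(\zeta)+\delta|X-e_3|^2\big).
\]
Then $\Phi_n/\lambda_n\to\re\zeta\cdot X+X_3f_0(\zeta)+\delta|X-e_3|^2$ in $C^\infty$, and the rescaled principal coefficients converge to constants.

At $(e_3,\zeta^0)$ the limiting weight has $X$-gradient $\tilde\xi$. Put $J=\lambda^{-1}\partial_z\nabla_X\Phi_n\cdot v\in\CC^2$. In the limit, $J$ is a nonzero multiple of $(v+v_3y)\cdot\partial_z\zeta$ there. The annihilator of $T_{\zeta^0}\cC$ is $\CC g_0\zeta^0$, so by assumption $J\ne0$ at all characteristic points. With $\cc=-\delta'\bar J$ we get, near $(e_3,\zeta^0)$,
\[
\cL/\lambda\le C\delta-c\delta'+C\delta'^2+o(1).
\]
This is negative if $\delta\ll\delta'\ll1$, so Lemma \ref{lem-carleman} applies with $\tau=1$ and $e=0$.

Apply it to $\chi t_n^{k'}w$, where $\chi$ is a cutoff equal to one near $(e_3,\zeta^0)$. After multiplication by $e^{-\Phi_n}$, the terms containing derivatives of $\chi$ are $O(e^{-c\lambda_n})$, by the definition of $f$ and interior estimates. The source term is at most a power of $\lambda_n$ times $|e^\varphi|$, so it also contributes $O(e^{-c\lambda_n})$, since $f_0>0$. By interior estimates, $t_n^{k'}e^{-\Phi_n}w$ is exponentially small at $(e_3,\zeta^n)$. This contradicts the choice of the sequence.

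Now let $\zeta^0$ lie on an exceptional line, given locally by the vanishing of a holomorphic coordinate $l$. By subharmonicity along a transversal disc, $f-f_0\ge-C\delta^2$ at some point with $|l|=\delta$. So the function $f-f_0+\delta^2\log(|l|/\delta)$ has a local maximum at a point $\zeta^\delta$ with $c\delta\le|l(\zeta^\delta)|$ and $|\zeta^\delta-\zeta^0|\le C\delta$, and $f(\zeta^\delta)\to f(\zeta^0)$. This point is regular, and the gradient of the added term is $O(\delta)$ there. We apply the regular case and let $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem-fzero}
We have $f=0$.
\end{lemma}

\begin{proof}
The statements of Lemma \ref{lem-f} are invariant under linear changes of coordinates that preserve the function $x_3$, and under multiplication of the tensors by constants. We may thus assume that $g_0=I$ and that, in case (A), the other tensor is the form
\[
g_1\xi\cdot\xi=\kappa_1\xi_1^2+\kappa_2\xi_2^2+(\xi_3+a\cdot\xi')^2,\qquad0<\kappa_1<\kappa_2 .
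\]
The inequality is strict because $\{x_3=0\}$ is not circular. Define
\[
S(\xi)=\xi_3+\max\{f(\zeta):\zeta\in\cC,\ \re\zeta=\xi\},\qquad\xi\in\RR^3\setminus0 .
\]
This function is upper semicontinuous and homogeneous. Suppose that a smooth homogeneous $S_0$ touches it from above at $\xi$, and let $\zeta$ be a maximizer. Plurisubharmonicity gives $S_0''(b,\bar b)\ge0$ for $b\in T_\zeta\cC$. Since $S_0''\xi=0$ and $T_\zeta\cC+\CC\xi=\CC^3$, it follows that $S_0''\ge0$. Hence $S$ is convex. It is the support function of a compact convex set $\Sigma$, and $\Sigma\subset\{y_3\ge0\}$ by Lemma \ref{lem-f}(a).

We must show that the open set $O=\{S>\xi_3\}$ is empty. By Alexandrov's theorem, $S$ can be touched from above at almost every $\xi\in O$. Put $Lv=(v',0)+v_3\nabla S(\xi)$, so that $\tilde\xi=(\xi',S(\xi))=L^T\xi$. Lemma \ref{lem-f}(b) gives $Lv=\kappa\zeta$ with $v=g\tz$ and $\kappa\in\CC$. We pair this with $\xi$ and use that $\tz$ and $\zeta$ are null. Taking real parts afterwards, we obtain
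\begin{equation}\label{eq:rayleigh}
\kappa=\frac{g\tilde\xi\cdot\tilde\xi}{|\xi|^2}>0,\qquad Lg\tilde\xi=\kappa\xi .
\end{equation}
Choose $\theta\in\CC$ with $|\theta|=1$ such that $b=\re(\theta v)$ has $b_3=0$. Then $g^{-1}b\cdot b=\kappa|\xi|^2$ and $|b|^2=|Lb|^2=\kappa^2|\xi|^2$. So $\kappa=|b|^2/(g^{-1}b\cdot b)$.

If $g=I$, this gives $\kappa=1$, and hence $S(\xi)=-\xi_3$. That can happen only on a null set, since $-e_3\notin\Sigma$. This settles case (B).

In case (A) we thus have $g=g_1$ and $\kappa\in[\kappa_1,\kappa_2]$ almost everywhere in $O$. The second identity in \eqref{eq:rayleigh} says that the locally Lipschitz function $\xi\mapsto g_1\tilde\xi\cdot\tilde\xi/|\xi|^2$ has zero gradient. So on each component of $O$ there is a constant $\kappa$ with
\begin{equation}\label{eq:quadric}
(S+a\cdot\xi')^2=(\kappa-\kappa_1)\xi_1^2+(\kappa-\kappa_2)\xi_2^2+\kappa\xi_3^2 .
\end{equation}
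There are three possibilities.
\begin{itemize}
\item If $\kappa_1<\kappa<\kappa_2$, both square roots have indefinite Hessian, contrary to convexity.
\item If $\kappa=\kappa_2$, convexity selects the positive root, and $\partial_3S\ge0$ forces $\xi_3\ge0$.
\item If $\kappa=\kappa_1$, then $\kappa_1\xi_3^2\ge(\kappa_2-\kappa_1)\xi_2^2$.
\end{itemize}
Thus $O$ misses the set $\{\xi_3<0,\ \kappa_1\xi_3^2<(\kappa_2-\kappa_1)\xi_2^2\}$, whose closure contains the plane $\xi_3=0$. Hence $S=0$ on that plane, and $\Sigma$ is a segment of the vertical axis. Then $S$ is piecewise linear. This is incompatible with \eqref{eq:quadric}, whose right-hand side has rank at least two. So $O$ is empty.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-thin}]
By Lemma \ref{lem-fzero}, compactness and \eqref{eq:apriori}, we have $|e^{-\varphi}w|\le C_\kappa|\zeta|^{-k'}e^{\kappa|\zeta|x_3}$ for $(x,s)$ near $0$, uniformly on compact sets of regular directions in both cones. Set $s=x_3$, so that $\varphi=\eta\cdot x'$, and sum over the roots. Then apply \eqref{eq:cauchy} with a small fixed $\vartheta$.
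\end{proof}

\subsection{Uniqueness of the parameters}

We use the rescaled variable $X=x/d$ and the function $q=X_3-\beta X_3^2+|X'|^2$ on a small ball $\cX$. For $\tau\ge1$ and $b>0$ put $\psi=\tau(b-q)$ and $r=e^{-\psi}$. Consider the statement
\[
I(\tau,b):\qquad\|R(x)\|_{dr}\le r\quad\text{for all }X\in\cX\text{ with }\psi\ge0 .
\]

\begin{proposition}\label{prop-step}
There are $\beta$, $\cX$, $b_0$, $\tau_0$ and $d_0$ such that $I(\tau,b)$ implies $I(2\tau,b-3\tau^{-1/2})$ whenever $\tau\ge\tau_0$, $b_0/2\le b\le b_0$ and $d\le d_0$.
\end{proposition}

This implies Proposition \ref{prop-local}. Indeed, enlarge $\tau_0$ so that $\sum_n3(2^n\tau_0)^{-1/2}<b_0/2$. By Proposition \ref{prop-thin}, $I(\tau_0,b_0)$ holds if $d$ is small. Iteration gives $R=0$ where $q<b_0/2$. There $hu=-P'Ru=0$ for all solutions $u$, so $h=0$.

\begin{proof}[Proof of Proposition \ref{prop-step}]
We use large absolute constants $A$ and $N_0$, and put $N=2N_0+20$ and $M=3N$. The constant $k$ is chosen after these. The remaining choices are made in the order $\beta$, $\cX$, $b_0$, $\tau_0$. All estimates are uniform for small $d$.

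\medskip
\emph{Step 1: the coefficients are much smaller than the radius.} Let $Q$ be the part of \eqref{eq:expand} with $|\alpha|\le M$, and let $Y=(h,(R_\alpha)_{|\alpha|\le M})$. We claim that
\begin{equation}\label{eq:small}
|\nabla_x^jY|\le Cd^{M+1}r^N\quad(j\le n_*),\qquad\|R(x)\|_{Cd\sqrt r}\le Cd^2\qquad\text{where }\psi\ge\sqrt\tau .
\end{equation}
The second bound follows from $I(\tau,b)$, \eqref{eq:wide} and the Cauchy--Schwarz inequality.

For the first, we work where $\psi\ge\sqrt\tau/2$. Let $F$ be bounded in $C^{k'}$ and vanish for $x_3<0$, so that $|F|\le Cd^{k'}$. Interpolation on balls of radius $cd/\tau$, on which $\psi$ varies by at most one, gives $|\nabla_x^jF|\le C\tau^j(\sup|F|)^{1-j/k'}$. Hence $|F|\le Cr^p$ with $p\ge1/2$ implies $|\nabla_x^jF|\le r^{0.9p}$ for $j\le k'/20$. Each use of this raises the lower bound on $\psi$ by one.

For a fixed solution $u$ we have $|Ru|\le Cr$ and $|(R-Q)u|\le Cr^M$. The identity $h(u+Ru)=-PRu$, for six solutions with independent values, gives $|Y|\le r^{1/2}$. Next,
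\[
(PQ+h)u=-hQu-P'(R-Q)u .
\]
In case (A), the gauge condition expresses the first variation of $X$ through $(R-Q)u^j$ and terms that are quadratic in $Ru^j$. So if $|Y|\le r^p$, then $\cE$ and its derivatives up to order $n(M)$ are $O(r^{1.8p}+r^{0.9M})$. Since $r$ increases with $x_3$, Lemma \ref{lem-linear} gives $|Y|\le r^{\min(1.5p,\,0.8M)}$. After finitely many repetitions, $|\nabla^j_xY|\le r^{2N}$. The geometric mean with the bound $|\nabla_x^jY|\le Cd^{k'-j}$ proves \eqref{eq:small}.

\medskip
\emph{Step 2: the weight.} From now on spatial derivatives are taken in $X$. Fix $|s|\le d$ and one of the roots above $\eta=d^{-1}e^{z_1}(1,z_2)$, where $z_2$ lies in a small disc and $\lambda=|e^{z_1}|>\tau^{2A}/4$. Let $g_0$ be the tensor of $m$ belonging to this root. Put $\zeta=\nabla\varphi$ and $v_0=e^{-z_1}g_0\zeta$.

The vector $v_0$ is independent of $z_1$. Its third component is bounded away from zero, because the root is simple. The vectors $v_0$ and $\partial_{z_2}v_0$ span the annihilator of $\zeta$, and $\bar v_0\cdot\zeta\neq0$, so these three vectors form a basis. Hence there is a unique smooth function $a(X,z_2)$ such that
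\[
W_0=\bar v_0\cdot\partial_X+a\,\partial_{z_2}\quad\text{satisfies}\quad W_0v_0\in\mathrm{span}(v_0,\bar v_0).
\]
For $0<\gamma\le1$ define
\[
\tp=2\psi-4\sqrt\tau-2\tau|z_2|^2,\quad\rho=(\lambda e^{-\tp})^{1+\gamma},\quad\Theta=N_0\tp+\frac{\tp^2}{2\tau b_0},\quad\varsigma=\frac{\tau^A\rho}\lambda .
\]
Let $\chi_0$ be a cutoff with values in $[0,1]$, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. Set
\[
\Phi=\re\varphi+\Pi,\qquad\Pi=\chi_0(\varsigma/4)\rho-\Theta,\qquad e=\tau^{-A/2}\lambda\big(1-\chi_0(\varsigma/2)\big).
\]
The derivatives of $\Pi$ of order $j$ are $O(\tau^{j+1-A}\lambda)$, and $\re\varphi$ is pluriharmonic in $z$. So for large $A$ the bounds required in Lemma \ref{lem-carleman} hold, uniformly in $\gamma$ and, for large $\tau$, independently of $b_0$. Where $\varsigma\le4$ we have $\tp>0$, and hence $\psi>2\sqrt\tau$. We will apply the lemma only to functions supported there. We may therefore replace $h$ by $(1-\chi_0(\psi/\sqrt\tau))h$ in the principal part of $\cP'$. By \eqref{eq:small}, this perturbation and its derivatives are $O(e^{-\sqrt\tau})$ on all of $\cX$.

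\medskip
\emph{Step 3: verification of \eqref{eq:levicond}.} In case (A), consider first the tensor of $m'$ that does not correspond to $g_0$. At characteristic points $v$ is null for its inverse, while $v_0$ is not, by regularity. So $J=\lambda^{-1}v\cdot\partial_z\zeta$ is bounded away from zero. The multiplier $\cc=-K\bar J$, with a large constant $K$, gives $\cL\le-\lambda$.

Now consider the tensor corresponding to $g_0$. Put $\Delta=\tz-\zeta$, so that $\re\Delta=\nabla\Pi$, and choose
\[
J=(\Delta\cdot v_0,\ \Delta\cdot\partial_{z_2}v_0),\qquad\cc=(2W_0\tp,\ a)-K\tau\bar J/\lambda .
\]
Suppose first that $\varsigma\le4$. Below, $o(1)$ refers to $\tau\to\infty$. By \eqref{eq:small} and $\lambda e^{-\tp}\le1+\rho$, replacing $m'$ by $m$ causes errors $O(\tau^{n_*}\lambda r^N)=o(1)(1+\rho)$, which we omit. At characteristic points $|\Delta|\le C\lambda$ and $\Delta\cdot v_0=O(|\Delta|^2/\lambda)$. Moreover $\Delta\cdot\bar v_0=2\nabla\Pi\cdot\bar v_0-\overline{\Delta\cdot v_0}$, and in particular
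\begin{equation}\label{eq:delta}
|\Delta|\le C(|J|+|\nabla\Pi|).
\end{equation}
We estimate the three contributions to \eqref{eq:levi}.

Since $W(g_0\zeta\cdot\zeta)=0$, the Hessian of $\re\varphi$ and the second term of \eqref{eq:levi} add up to
\begin{align*}
&\re\Big(e^{-z_1}\big[\Delta\cdot W(g_0\zeta)+\tfrac12(Wg_0)\Delta\cdot\Delta\big]\Big)\\
&\qquad=\re\big(\Delta\cdot W_0v_0+2(W_0\tp)\,\Delta\cdot v_0\big)-K\tau|J|^2/\lambda+O(|\Delta|^2/\lambda)\\
&\qquad\le C_1|\nabla\Pi|-\tau|\Delta|^2/\lambda+o(1)(1+\rho).
\end{align*}
Here $K$ was chosen large, using \eqref{eq:delta}. The constant $C_1$ does not depend on $\beta$.

For the Hessian of $\Pi$, write $W=W_1+O(\tau|\Delta|/\lambda)$ with $W_1=W_0+2(W_0\tp)\partial_{z_1}$. The point of this choice is that $W_1\rho=0$. With $\Lambda=(1+\gamma)\rho+N_0+\tp/(\tau b_0)$ we have $\nabla\Pi=-\Lambda\nabla\tp$ and
\[
\Pi''(W,\overline W)\le-\Lambda\,\tp''(W_0,\overline{W_0})-\frac{|W_0\tp|^2}{\tau b_0}+C(1+\rho)+o(1)\frac{|\Delta|^2}\lambda .
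\]
For the error we used $\tau^{n_*}(1+\rho)|\Delta|/\lambda\le(1+\rho)+o(1)|\Delta|^2/\lambda$, which holds because $1+\rho\le5\tau^{-A}\lambda$.

Finally, $D_j\bar\Delta=2\partial_{\bar z_j}\nabla\Pi$, and $(2W_0\tp,a)$ does not depend on $z_1$ or $\sigma$. So $D_2\cc_1=O(\tau)$, while the other three derivatives $D_j\cc_l$ are $O(1+\tau|\Delta|/\lambda)$. The last term of \eqref{eq:levi} is therefore at most $C\tau+|\Delta|^2/\lambda$.

Choose $\beta$ large, and then $\cX$ and the $z_2$-disc small, so that
\[
\tp''(W_0,\overline{W_0})\ge C_1|\nabla\tp|+\tau,\qquad|W_0\tp|\ge c\tau .
\]
This is possible because the third component of $v_0$ does not vanish. Adding the three contributions gives $\cL\le(C-c^2/b_0)\tau$ for large $\tau$, with $C$ independent of $b_0$. For small $b_0$ this is at most $-C_0\tau$. We also take $b_0$ so small that $\{X_3\ge0,\ \tp\ge0\}$ stays in a fixed compact part of $\cX$ and of the $z_2$-disc.

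Where $\varsigma>4$, we bound all terms containing $\Pi$ or $h$ by their moduli. The same computation then gives $\cL\le\tau^{n_*-A}\lambda\le e-C_0\tau$. So \eqref{eq:levicond} holds everywhere.

\medskip
\emph{Step 4: conclusion.} Apply Lemma \ref{lem-carleman} to $\chi w$, where $w=Ru^s_\zeta$ and $\chi=\chi_0(\varsigma)\chi_0(\tau^{2A}/\lambda)$. This function has compact support, because $\gamma>0$ and $w=0$ for $X_3<0$. On its support $N_0\tp\le\Theta\le(N_0+1)\tp$ and $r^2\le e^{-\tp}$. There are four kinds of terms on the right-hand side. Derivatives of $w$ are bounded by interior estimates at the scale $1/\lambda$.
\begin{itemize}
\item By \eqref{eq:small}, $|e^{-\varphi}\cP'w|\le C\lambda^3r^N$. Also $\lambda^4e^{-\rho}\le Ce^{4\tp}$.
\item We have $|e^{-\varphi}\bar\partial_zw|\le Ce^{-c\lambda}$, while $\Theta\le C\tau\ll\lambda$.
\item Where $1\le\varsigma\le2$, \eqref{eq:expand} and \eqref{eq:small} give $|e^{-\varphi}w|\le C\lambda e^{C\lambda\sqrt r}$. There $\sqrt r\le e^{-\sqrt\tau}$, $\rho\ge\lambda\tau^{-A}\ge\sqrt\lambda/2$ and $e^\Theta\le\lambda^{2N_0+2}$.
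\item Where $\tau^{2A}/2\le\lambda\le\tau^{2A}$, we use the first bound in \eqref{eq:small} for $|\alpha|\le M$ and the second for $|\alpha|>M$. This gives $|e^{-\varphi}w|\le C\lambda^{M+2}r^N$.
\end{itemize}
In each case the weighted term is $O(1/\lambda)$, which is square integrable in $z$. Hence $\|e^{-\Phi}\chi w\|_{L^2}\le C$ uniformly in $\gamma$. We let $\gamma\to0$ and use interior estimates in $(X,z)$ at the scale $1/\lambda$. For $\tp\ge\sqrt\tau$ and $\lambda\ge e^{\tp}/2$ this yields
\[
|e^{-\varphi}w|\le C\lambda^{n_*}\exp(\lambda e^{-\tp}-N_0\tp)\le C\exp(2\lambda e^{-\tp}-\tp),
\]
provided that $N_0$ is at least one more than this absolute exponent.

Now take $|z_2|=\tau^{-1/2}$, set $s=x_3$, and sum over the roots. By Lemma \ref{lem-cgo} and \eqref{eq:cauchy},
\[
\|R(x)\|_{12\sqrt\tau\,de^{-\tp}}\le Ce^{-\tp},\qquad\tp=2\psi-4\sqrt\tau-2 .
\]
The exponent in $I(2\tau,b-3\tau^{-1/2})$ is $2\psi-6\sqrt\tau$. So that statement follows from the last bound where $\psi\ge6\sqrt\tau$, and from $I(\tau,b)$ elsewhere.
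\end{proof}

\section{Proof of Theorems \ref{thm-analytic} and \ref{thm-vacuum}}\label{sec:global}

We first pass to interior sources and prove an approximation result. We then construct the operator $T$ and use Proposition \ref{prop-local} to continue the identification of the two media through the domain.

\subsection{Reduction to interior sources and Runge approximation}\label{sec:runge}

Extend $m_1$ analytically. Push a small piece of $\Gamma$ outwards to obtain a smooth domain $\tO$ such that $D=\tO\setminus\overline\Omega$ is connected, and extend $m_2$ by $m_1$. Multiply both permittivities by $1+i\varrho$, where $0\le\varrho\in C_c^\infty(D)$ is not identically zero.

The problem $P_ju=F$ in $\tO$, $\nu\wedge E=0$ on $\partial\tO$, then has a unique solution $u=\cG_jF$ for every $F\in L^2$. Indeed, for $F=0$ the energy identity gives $E=0$ where $\varrho>0$, so $u=0$ by unique continuation, and the Fredholm alternative applies \cite{We1980}. The operator $\cG_j$ is symmetric for the bilinear pairing, and it depends continuously on $\omega$ and on the coefficients in $L^\infty$. For $F\in C_c^\infty(D)$ the field $\cG_jF$ is continuous up to the boundary \cite{AC2014}.

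Let $F$ be supported in $D$. Replace $\cG_1F$ in $\Omega$ by a solution for $m_2$ with the same Cauchy data on $\Gamma$. The resulting field solves the problem for $m_2$. Hence
\begin{equation}\label{eq:interior}
\cG_1F=\cG_2F\quad\text{in }D\qquad\text{for all }F\in C_c^\infty(D).
\end{equation}
This is the only use of the boundary data.

\begin{remark}\label{rem-interior}
Suppose that one is given instead, for a ball $D\Subset\Omega$, all pairs $(F,u|_D)$ with $Pu=F$, $\supp F\subset D$, and $\nu\wedge E=0$ on $\partial\Omega$. Taking $u$ compactly supported in $D$ shows that these data determine the medium in $D$. Regarding the term with $\varrho$ as a source, we obtain \eqref{eq:interior} with $\tO=\Omega$. So all three theorems hold for these data without any a priori agreement of the media, with a diffeomorphism that is the identity on $D$.
\end{remark}

The next lemma uses the duality argument of \cite{RS2019}.

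\begin{lemma}\label{lem-runge}
Let $K\subset\tO$ be a union of at most two small disjoint closed balls, and let $O\Subset D\setminus K$ be a ball. Let $P_ju=0$ and $|u|\le1$ in a fixed neighborhood of $K$. Then there are $F_n\in L^2(O)$ with
\[
\|u-\cG_jF_n\|_{L^2(K)}\le e^{-n},\qquad\|F_n\|_{L^2}\le e^{C(n+1)} .
\]
Moreover, the values of the fields $\cG_jF$, $F\in C_c^\infty(D)$, at two distinct points of $\tO$ fill $\CC^{12}$.
\end{lemma}

\begin{proof}
For $F'\in L^2(K)$ put $v=\cG_jF'$. With a cutoff $\chi$ equal to one near $K$ we have $\langle u,F'\rangle=\langle[P_j,\chi]u,v\rangle$. Three-ball inequalities in the connected set $\tO\setminus K$ bound this by
\[
C\|v\|_{L^2(O)}^\theta\|F'\|^{1-\theta}\le e^{C(n+1)}\|v\|_{L^2(O)}+e^{-n}\|F'\|
\]
for some $\theta>0$. The Hahn--Banach theorem and the symmetry of $\cG_j$ give $F_n$.

For the last statement it now suffices that local solutions take arbitrary values at a point. On a small ball, take static fields $(\nabla a_1,\nabla a_2)$ with $\nabla\cdot\eps\nabla a_1=\nabla\cdot\mu\nabla a_2=0$ and affine boundary values. A Neumann series in $\omega$ corrects them to solutions. By Schauder estimates these solutions tend uniformly to the prescribed constant fields as the radius tends to zero.
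\end{proof}

\subsection{Construction of the operator $T$}\label{sec:transfer}

Consider Theorem \ref{thm-analytic}. We call $p_1,p_2\in\tO$ \emph{matched} if there is a local $C^2$ diffeomorphism $\Psi$ with $\Psi(p_1)=p_2$ and
\begin{equation}\label{eq:match}
\Psi^*m_2=m_1,\qquad\Psi^*\cG_2F=\cG_1F\quad\text{for all }F\in C_c^\infty(D).
\end{equation}
By Lemma \ref{lem-runge}, a point has at most one partner, in either direction. By \eqref{eq:interior}, points of $D$ are matched with themselves. Let $\cA$ be the component containing $D$ of the open set of points $p_1$ that have a partner. The local maps combine to an injective map $\Psi:\cA\to\tO$. It is a local isometry for the metrics $(\det\mu_j)\mu_j^{-1}$, so $D\Psi$ and its inverse are bounded.

Let $F'$ be compactly supported in $\cA$; sources transform as two-forms. The field $\Psi^*\cG_2\Psi_*F'-\cG_1F'$ solves the homogeneous system in $\cA$. It vanishes in $D$, by symmetry and \eqref{eq:match}. Hence
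\begin{equation}\label{eq:green}
\Psi^*\cG_2\Psi_*F'=\cG_1F'\quad\text{in }\cA .
\end{equation}

\begin{lemma}\label{lem-touch}
Let a ball $B\subset\cA$ have a point $p\in\tO\setminus(\cA\cup\cU)$ on its boundary. Then the tangent plane of $\partial B$ at $p$ is a circular plane of $m_1$.
\end{lemma}

\begin{proof}
The map $\Psi|_B$ is Lipschitz, so it has a limit $p_2$ at $p$. The values $\cG_1F(p)$ fill $\CC^6$, and hence so do the values $\cG_2F(p_2)$. By the boundary condition, $p_2\notin\partial\tO$. By injectivity, $p_2\notin D$.

By Lemma \ref{lem-runge} and Section \ref{sec:lin}, there is a gauge at $p$ consisting of fields $\re\cG_1F_j$. Let $X_1$ and $X_2$ be the maps \eqref{eq:gauge} formed from $\re\cG_1F_j$ and $\re\cG_2F_j$. Then $X_2\circ\Psi=X_1$ in $B$ near $p$. The bounds on $D\Psi$ show that $X_2$ is defined near $p_2$ and is a coordinate system there. So $X_2^{-1}\circ X_1$ extends $\Psi|_B$ to a neighborhood of $p$; we again call it $\Psi$. Put $m=m_1$ and $m'=\Psi^*m_2$. This costs two derivatives, which is harmless. Choose analytic coordinates in which $p=0$ and $B=\{x_3<0\}$ locally.

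To prove (T1), let $u$ be a solution in $B_d$ with $|u|\le1$, and take $F_n$ from Lemma \ref{lem-runge} with $K=\overline B_{d/2}$. The fields $v_n=\Psi^*\cG_2(F_{n+1}-F_n)$ solve $P'v_n=0$. In $L^2$ they are $O(e^{Cn})$ on $B_{d/2}$ and $O(e^{-n})$ on its lower half. Let $\theta(t)$ be a cutoff equal to $0$ for $t<-1$ and to $1$ for $t>-1/2$. Lemma \ref{lem-classical}, applied to $\theta(nx_3)v_n$ with $\lambda=n$ and $\ell=0$, gives $|v_n|\le Ce^{-n/2}$ in a fixed smaller ball. Thus $Tu=\lim\Psi^*\cG_2F_n$ exists there and equals $u$ for $x_3<0$. It depends linearly on $u$, by unique continuation.

To prove (T2), let $\chi\in C_c^\infty(B_d)$ equal one on $B_{d/2}$, and put $\theta_\delta=\theta(x_3/\delta)$. Then
\[
\chi\theta_\delta u=\cG_1F'+\cG_1F'',\qquad F'=\chi[P,\theta_\delta]u,\qquad F''=\theta_\delta[P,\chi]u .
\]
Here $F'$ is supported in $\cA$, and $F''$ vanishes in $B_{d/2}$. Both are bounded by $C_\delta\sup_{B_d\cap\{x_3>-\delta\}}|u|$. In a ball independent of $\delta$, the field $\Psi^*\cG_2\Psi_*F'+T\cG_1F''$ solves the homogeneous system for $m'$ where $x_3>-\delta/2$. By \eqref{eq:green} it equals $u$ where $-\delta/2<x_3<0$. So it equals $Tu$ for $x_3>-\delta/2$, and (T2) follows.

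By unique continuation, $T\re\cG_1F_j=\Psi^*\re\cG_2F_j$, so the gauge condition holds. If the tangent plane were not circular, Proposition \ref{prop-local} would give $m'=m$ near $p$. Then \eqref{eq:match} would hold near $p$, by unique continuation, and $p$ would belong to $\cA$.
\end{proof}

\subsection{Global uniqueness}\label{sec:end}

We use a theorem of Bony \cite{B1969}, in the form given in \cite[Vol.~I, Section 8.5]{H}. Let $S$ be a nonempty proper closed subset of a connected manifold. Its \emph{normal set} consists of the nonzero covectors $\pm df(p)$, where $f\in C^2$ attains its maximum over $S$ at $p\in S$. The normal set is not empty, and the smooth real functions on the cotangent bundle minus the zero section that vanish on it are closed under Poisson brackets.

The set $\tO\setminus\cU$ is connected. Suppose that $S=\tO\setminus(\cU\cup\cA)$ is not empty, and let $(p,\xi)$ be a normal. By Lemma \ref{lem-touch}, every normal annihilates a circular plane. Let $V$ be a local vector field tangent to the plane field annihilated by $\xi$. Multiply the symbol of $V$ by a cutoff that equals one near $(p,\xi)$ and vanishes near the conormals of the other plane field. The product vanishes on the normal set. So $\xi$ annihilates all iterated brackets of such fields, contrary to nondegeneracy. Hence $\cA\supset\tO\setminus\cU$.

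The transformation law of the Christoffel symbols bounds the derivatives of $\Psi$ up to order $k+1$ on $\tO\setminus\cU$. Almost every line in a given direction misses $\cU$, so $\Psi\in W^{k+1,\infty}(\tO)$. Thus $\Psi$ extends to a $C^k$ map of the closure, with invertible differential, and \eqref{eq:match} holds everywhere. By Lemma \ref{lem-runge} and the boundary condition, $\Psi^{-1}(\partial\tO)=\partial\tO$ and $\Psi$ is injective in $\tO$. So $\Psi$ is a diffeomorphism of the closure of $\tO$. Being the identity on $D$, it restricts to a diffeomorphism of $\overline\Omega$ that fixes an open part of $\Gamma$.

On $\partial\Omega$ the map $\Psi$ is an isometry between two metrics that agree on $\Gamma$. Following geodesics, we see that the set of points of $\Gamma$ at which it has the $1$-jet of the identity is open, as well as closed. Since $\Gamma$ is connected, $\Psi$ is the identity on $\Gamma$. This proves Theorem \ref{thm-analytic}. \qed

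\medskip
For Theorem \ref{thm-vacuum}, rescale the fields and the coordinates so that $m_1$ is as in case (B). Let $\cA$ be the component containing $D$ of the interior of $\{m_1=m_2\}$. By unique continuation, \eqref{eq:match} and \eqref{eq:green} hold on $\cA$ with $\Psi$ the identity. If $\cA\ne\tO$, some ball in $\cA$ touches $\tO\setminus\cA$ at a point $p$.

We must flatten its boundary without changing the medium $m_1$, or else check that the local argument tolerates an analytic change of coordinates. We do the latter. Let $Y\mapsto$ its transform denote the passage to analytic coordinates in which the ball is $\{x_3<0\}$ and the lines $x'=\mathrm{const}$ are its radii. In these coordinates $m_1$ is analytic with $\eps=\mu$. Sections \ref{sec:aug} and \ref{sec:local} use the constancy of the coefficients in case (B) only in the proofs of Lemmas \ref{lem-cgo} and \ref{lem-linear} and in the statement on jets, which is invariant.

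Lemma \ref{lem-cgo} follows from the proof given for case (A): there are two roots, and all six components satisfy transport equations. For Lemma \ref{lem-linear}, rewrite $Q$ in Cartesian coordinates and eliminate normal derivatives and normal components by the equations. This gives an operator of the same form, of order at most $M+1$. The Nullstellensatz argument expresses all derivatives of some order of its coefficients and of $h$ through the equations, and we integrate along the radii. Thus Proposition \ref{prop-local} holds in the flattening coordinates.

Properties (T1) and (T2) are proved as in Lemma \ref{lem-touch}. It follows that $m_1=m_2$ near $p$, which is a contradiction. \qed

\section{Proof of Theorem \ref{thm-generic}}\label{sec:generic}

\subsection{Density of nondegenerate analytic media}

Near a biaxial point let $n$ be a unit normal to one of the fields of circular planes, and put $c_n=n\cdot\nabla\wedge n$. This plane field is bracket generating at a point unless $c_n=0$ and $n\wedge\nabla c_n=0$ there. These are three independent conditions on the $2$-jet of $n$. The map $(\eps,\mu)\mapsto n$ is a submersion, because it commutes with rotations. Failure of biaxiality is a condition of codimension two.

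So the closure of the set of $2$-jets of media with one of these defects is a semialgebraic set of codimension at least two. Fix a Whitney stratification of it. By Thom's transversality theorem (see \cite{GM1988}), the smooth media whose $2$-jet is transversal to it form an open dense set. For such a medium the defects lie in a closed set of dimension at most one, so the medium is nondegenerate. Polynomial media are dense, and hence so are nondegenerate analytic media. The same argument applies within the nonmagnetic media.

\subsection{The category argument}

Fix $\Gamma$ for the moment. Put $\delta(m,m')=\inf\|\Psi^*m'-m\|_{C^2}$, where $\Psi$ runs over the $C^3$ diffeomorphisms of $\overline\Omega$ that are the identity on $\Gamma$. If $m,m'$ are smooth and $\delta(m,m')=0$, then they are equivalent. Indeed, the transformation law of the Christoffel symbols bounds a minimizing sequence and its inverses in $C^3$, and it shows that a limit is smooth.

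Let $\mathcal B_n$ be the set of smooth media $m$ for which there are $\omega\in[1/n,n]$ and a smooth medium $m'=(\eps',\mu')$, agreeing with $m$ to infinite order on $\Gamma$, such that
\[
\|m'\|_{C^{k+1}}\le n,\qquad\eps',\mu'\ge\tfrac1nI,\qquad C_\Gamma(m;\omega)=C_\Gamma(m';\omega),\qquad\delta(m,m')\ge\tfrac1n .
\]
We claim that the closure of $\mathcal B_n$ contains no nondegenerate analytic medium $m$. Suppose that $m_j\in\mathcal B_n$ converge to such an $m$, with associated $m_j'$ and $\omega_j$. Along a subsequence, $\omega_j\to\omega$ and $m_j'\to m'$ in $C^k$. The limit $m'$ agrees with $m$ up to order $k$ on $\Gamma$.

Choose $\tO$ and $\varrho$ for $m$ as in Section \ref{sec:runge}. Extend the $m_j$ smoothly so that they converge to the extension of $m$, and extend $m_j'$ by $m_j$. Each pair $(m_j,m_j')$ satisfies \eqref{eq:interior}. By continuity of the solution operators, so does $(m,m')$. Sections \ref{sec:transfer} and \ref{sec:end} then give $\Psi^*m'=m$ for a $C^k$ diffeomorphism $\Psi$ that is the identity on $\Gamma$. Hence $\delta(m_j,m_j')\le\|\Psi^*m_j'-m_j\|_{C^2}\to0$, a contradiction.

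Thus each $\mathcal B_n$ is nowhere dense. Let $\mathcal R$ be the complement of the union of these sets, over all $n$ and all $\Gamma$ in a countable base of connected open subsets of $\partial\Omega$. It is residual in the Baire space of smooth media.

Equality of the data on a patch implies equality on every smaller patch. So under the hypotheses of the theorem, $m_1=\Psi^*m_2$ with $\Psi$ the identity on an open part of $\Gamma$. As in Section \ref{sec:end}, $\Psi$ is then the identity on all of $\Gamma$.

The same argument applies within the nonmagnetic media. There $\Psi^*(\mu_oI)=\mu_oI$, so $\Psi$ is an orientation preserving Euclidean isometry. It fixes a piece of surface, and is therefore the identity. \qed

\appendix
\section{Proof of the Carleman estimates}

\begin{proof}[Proof of Lemma \ref{lem-classical}]
For bounded $\lambda$ there is nothing to prove. Fix $x_0'$ near $0$, and put $t=x_3+|x'-x_0'|^2$ and $\Phi=\ell+C_2\lambda(t-\beta t^2)$. Choose $\beta$ large, then $c$ small, and then $C_2$ large. On $\{x_3\ge-c,\ t\le2c\}$ the function $-\Phi/(C_2\lambda)$ then satisfies H\"ormander's subellipticity condition, uniformly, for both scalar operators in \eqref{eq:elliptic}. The classical Carleman estimate \cite[Vol.~IV, Chapter 28]{H} absorbs the first order terms and applies to $\chi_0(t/c)w$, with $\chi_0$ as in Section \ref{sec:local}. For large $C_2$ both the source and the cutoff terms are bounded by $C\lambda^{n_*}ae^\Phi$. Interior estimates at the scale $1/\lambda$ give the claim on the line $x'=x_0'$.
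\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-carleman}]
Let $U$ be a component of $e^{-\Phi}w$, and let $g$ be the corresponding tensor. Put
\[
\mathsf A=e^{-z_1}e^{-\Phi}g^{jl}\partial_j\partial_l\,e^{\Phi},\qquad \mathsf B_j=\partial_{\bar z_j}+\Phi_{\bar z_j},\qquad \mathsf C_j=\Op(2\cc_j).
\]
Here $\Op$ is the Weyl quantization in $x$. For fixed $z$ we use the semiclassical calculus with parameter $1/\lambda$. Let $\|\cdot\|_2$ be the $L^2$ norm in $z$ of the semiclassical $H^2$ norm in $x$. The principal symbol of $\mathsf A$ is $a=e^{-z_1}g\tz\cdot\tz$, and ellipticity for large $\sigma$ gives $\|U\|_2\le C(\|U\|+\|\lambda^{-1}\mathsf AU\|)$. We call a term \emph{admissible} if it is bounded by
\[
C\tau\Big(\|U\|^2+\|\mathsf AU\|^2+\sum_j\|\lambda \mathsf B_jU\|^2\Big).
\]
Expanding $\|\mathsf A^*U+\sum \mathsf B_j^*\mathsf C_jU\|^2\ge0$ gives
\begin{multline}\label{eq:square}
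0\le\|\mathsf AU\|^2+([\mathsf A,\mathsf A^*]U,U)+2\re\sum_j(\mathsf B_j\mathsf A^*U,\mathsf C_jU)\\
+\sum_{j,l}([\mathsf B_l,\mathsf B_j^*]\mathsf C_jU,\mathsf C_lU)+\sum_{j,l}(\mathsf B_l\mathsf C_jU,\mathsf B_j\mathsf C_lU).
\end{multline}
We commute each $\mathsf B_j$ to the right. The terms in which it falls on $U$ are admissible. The commutators are
\begin{align*}
[\mathsf A,\mathsf A^*]&=8\Op\Big(\Phi_{xx}(v,\bar v)+\tfrac12\re\big(e^{-z_1}(\bar v\cdot\partial_xg)\tz\cdot\tz\big)\Big)+O(1),\\
[\mathsf B_j,\mathsf A^*]&=4\Op(\bar v\cdot\nabla_x\Phi_{\bar z_j})-\delta_{j1}\mathsf A^*+O(1),\\
[\mathsf B_l,\mathsf B_j^*]&=2\Phi_{z_j\bar z_l},\qquad[\mathsf B_l,\mathsf C_j]=2\Op(D_l\cc_j)+O(\tau/\lambda),
\end{align*}
where the errors are measured from semiclassical $H^2$ to $L^2$. The term
\[
(\mathsf A^*U,\mathsf C_1U)=(U,\mathsf C_1\mathsf AU)+(U,[\mathsf A,\mathsf C_1]U)
\]
is admissible, since $[\mathsf A,\mathsf C_1]=O(\tau)$. Replacing compositions by products of symbols in the three sums causes errors $O(\tau)$, $O(\tau^2\cdot(\lambda/\tau)/\lambda)$ and $O(\tau^2/\lambda)$, respectively. All of these are $O(\tau)$. Thus \eqref{eq:square} becomes
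\begin{equation}\label{eq:reduced}
0\le8\re(\Op(\cL)U,U)+\text{admissible terms}.
\end{equation}

Since $|\nabla_x\Phi|\ge c\lambda$, the $\sigma$-gradients of the real and imaginary parts of $a$ are uniformly independent where $a=0$. Using these two functions as local coordinates, we can write, by \eqref{eq:levicond},
\[
\cL+C_0\tau-e=-p+\re(\bar ba),\qquad p\ge0 .
\]
Here $p$ is supported in $|\sigma|\le C\lambda$ and has seminorms $O(\tau\lambda)$, while $b$ has order one and seminorms $O(\tau)$. These bounds do not depend on $C_0$, because $C_0\tau\le\lambda$. The sharp G\aa rding inequality \cite[Theorem 4.32]{Z2012} gives $\Op(p)\ge-C\tau$, and the term $\re(\bar ba)$ is admissible. Since $eU=0$, dividing \eqref{eq:reduced} by $\tau$ yields
\[
C_0\|U\|^2\le C\Big(\|U\|^2+\|\mathsf AU\|^2+\sum_j\|\lambda \mathsf B_jU\|^2\Big).
\]
We sum over the six components. The first order terms of $\cP$ contribute at most $C\|e^{-\Phi}w\|_2$ to $\|\mathsf AU\|$. They are absorbed when $C_0$ is large, and the lemma follows.
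\end{proof}

\begin{thebibliography}{DKSU09}

\bibitem[AC14]{AC2014} G.~S. Alberti and Y. Capdeboscq, Elliptic regularity theory applied to time harmonic anisotropic Maxwell's equations with less than Lipschitz complex coefficients, \emph{SIAM J. Math. Anal.} 46 (2014).

\bibitem[Bon69]{B1969} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} 19 (1969).

\bibitem[BMR16]{BMR2016} B.~M. Brown, M. Marletta, and J.~M. Reyes, Uniqueness for an inverse problem in electromagnetism with partial data, \emph{J. Differential Equations} 260 (2016).

\bibitem[CC03]{CC2003} F. Cakoni and D. Colton, A uniqueness theorem for an inverse electromagnetic scattering problem in inhomogeneous anisotropic media, \emph{Proc. Edinb. Math. Soc.} 46 (2003).

\bibitem[Cal80]{C1980} A.~P. Calder\'on, On an inverse boundary value problem, in \emph{Seminar on Numerical Analysis and its Applications to Continuum Physics}, Soc. Brasil. Mat., 1980.

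\bibitem[COS09]{COS2009} P. Caro, P. Ola, and M. Salo, Inverse boundary value problem for Maxwell equations with local data, \emph{Comm. Partial Differential Equations} 34 (2009).

\bibitem[COST15]{COST} F.~J. Chung, P. Ola, M. Salo, and L. Tzou, Partial data inverse problems for Maxwell equations via Carleman estimates, arXiv:1502.01618.

\bibitem[DS11]{DS2011} N.~S. Dairbekov and V.~A. Sharafutdinov, On conformal Killing symmetric tensor fields on Riemannian manifolds, \emph{Siberian Adv. Math.} 21 (2011).

\bibitem[DKSU09]{DKSU2009} D. Dos Santos Ferreira, C.~E. Kenig, J. Sj\"ostrand, and G. Uhlmann, On the linearized local Calder\'on problem, \emph{Math. Res. Lett.} 16 (2009).

\bibitem[EY06]{EY2006} M. Eller and M. Yamamoto, A Carleman inequality for the stationary anisotropic Maxwell system, \emph{J. Math. Pures Appl.} 86 (2006).

\bibitem[GM88]{GM1988} M. Goresky and R. MacPherson, \emph{Stratified Morse Theory}, Springer, 1988.

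\bibitem[HT23]{HT2023} S. Holman and V. Torega, Boundary recovery of anisotropic electromagnetic parameters for the time harmonic Maxwell's equations, arXiv:2303.06688.

\bibitem[H\"or]{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I--IV}, Springer, 1983--1985.

\bibitem[KSU11]{KSU2011} C.~E. Kenig, M. Salo, and G. Uhlmann, Inverse problems for the anisotropic Maxwell equations, \emph{Duke Math. J.} 157 (2011).

\bibitem[KLS06]{KLS2006} Y. Kurylev, M. Lassas, and E. Somersalo, Maxwell's equations with a polarization independent wave velocity: direct and inverse problems, \emph{J. Math. Pures Appl.} 86 (2006).

\bibitem[LLS20]{LLS2020} M. Lassas, T. Liimatainen, and M. Salo, The Poisson embedding approach to the Calder\'on problem, \emph{Math. Ann.} 377 (2020).

\bibitem[LU01]{LU2001} M. Lassas and G. Uhlmann, On determining a Riemannian manifold from the Dirichlet-to-Neumann map, \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001).

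\bibitem[Lin26]{L2026} Y.-H. Lin, The anisotropic Calder\'on problem: rigidity near the Euclidean metric, arXiv:2609.17261.

\bibitem[MS26]{MS2026} S. Mu\~noz-Thon and P. Stefanov, Local rigidity of conformally Euclidean metrics for the anisotropic Calder\'on problem, arXiv:2609.13400.

\bibitem[OPS93]{OPS1993} P. Ola, L. P\"aiv\"arinta, and E. Somersalo, An inverse boundary value problem in electrodynamics, \emph{Duke Math. J.} 70 (1993).

\bibitem[OS96]{OS1996} P. Ola and E. Somersalo, Electromagnetic inverse problems and generalized Sommerfeld potentials, \emph{SIAM J. Appl. Math.} 56 (1996).

\bibitem[Ope26]{OAI2026} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, September 2026, github.com/openai/math.

\bibitem[Pic18]{P2018} M. Pichler, Inverse problems for Maxwell's equations in a slab with partial boundary data, arXiv:1806.08772.

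\bibitem[RS19]{RS2019} A. R\"uland and M. Salo, Quantitative Runge approximation and inverse problems, \emph{Int. Math. Res. Not.} (2019).

\bibitem[SIC92]{SIC1992} E. Somersalo, D. Isaacson, and M. Cheney, A linearized inverse boundary value problem for Maxwell's equations, \emph{J. Comput. Appl. Math.} 42 (1992).

\bibitem[SU87]{SU1987} J. Sylvester and G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, \emph{Ann. of Math.} 125 (1987).

\bibitem[Wag72]{W1972} C. Wagschal, Probl\`eme de Cauchy analytique \`a donn\'ees m\'eromorphes, \emph{J. Math. Pures Appl.} 51 (1972).

\bibitem[Web80]{We1980} C. Weber, A local compactness theorem for Maxwell's equations, \emph{Math. Methods Appl. Sci.} 2 (1980).

\bibitem[Zwo12]{Z2012} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
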